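\documentclass{amsart}
\usepackage{amssymb,amsmath,hyperref}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{problem}{Problem}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}\newcommand{\F}{\mathbb{F}}\newcommand{\E}{\mathbb{E}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\gB}{\mathsf{B}}\newcommand{\gG}{\mathsf{G}}\newcommand{\gH}{\mathsf{H}}
\newcommand{\gK}{\mathsf{K}}\newcommand{\gR}{\mathsf{R}}\newcommand{\gS}{\mathsf{S}}
\newcommand{\gT}{\mathsf{T}}\newcommand{\gU}{\mathsf{U}}\newcommand{\gV}{\mathsf{V}}
\newcommand{\gW}{\mathsf{W}}
\newcommand{\eps}{\varepsilon}\newcommand{\ml}{\langle}\newcommand{\mr}{\rangle}
\newcommand{\cE}{\mathcal{E}}\newcommand{\cJ}{\mathcal{J}}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}
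\DeclareMathOperator{\Ric}{Ric}\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Fit}{Fit}\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}\DeclareMathOperator{\Mx}{Mx}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[The index in the Margulis Lemma]{The optimal order of the index in the Margulis Lemma for manifolds with Ricci curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

The purpose of this paper is to determine how fast the index in the generalized Margulis Lemma grows with the dimension.

\begin{mainthm}[Margulis Lemma with index of optimal order]\label{main}
There are an absolute constant $C$ and numbers $\eps(n)>0$, $n\ge2$, with the following property. Let $M$ be a complete Riemannian $n$-manifold with $\Ric\ge-(n-1)$ on $B_1(p)$, and let $\eps\le\eps(n)$. Then the image of
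\[\pi_1\bigl(B_\eps(p),p\bigr)\to\pi_1\bigl(B_1(p),p\bigr)\]
has a normal nilpotent subgroup of index at most $n^{Cn}$.
\end{mainthm}

In this bound only the value of $C$ can be improved.

\begin{mainthm}\label{examples}
For $k\ge2$ and $n\ge8k-1$ there is a closed $n$-manifold with $\Ric>0$ whose fundamental group maps onto the symmetric group $\Sym(k)$.
\end{mainthm}

These manifolds can be scaled down to any diameter, and a nilpotent subgroup of $\Sym(k)$ has order at most $2^{k-1}$ \cite{Dix}. So the smallest index bound $I(n)$ which is valid for some positive $\eps$ satisfies
\[\bigl(\tfrac18-o(1)\bigr)\,n\log n\le\log I(n)\le C\,n\log n.\]

That $I(n)$ is finite was conjectured by Gromov and proved by Kapovitch and Wilking \cite{KW}, after work of Fukaya and Yamaguchi \cite{FY} and of Kapovitch, Petrunin and Tuschmann \cite{KPT} on sectional curvature. There are extensions to Alexandrov spaces \cite{XY} and to RCD spaces \cite{DSZZ}. All these proofs argue by contradiction and give no value for the index. Breuillard, Green and Tao \cite{BGT} derived virtual nilpotency from a packing bound alone, but they control the index only modulo a finite normal subgroup. By examples of Bru\`e, Naber and Semola \cite{BNS}, no index bound holds for abelian subgroups, even if $\Ric>0$.

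Kapovitch and Wilking also show that their subgroup has a nilpotent basis of length at most $n$. We do not obtain this for the subgroup in Theorem~\ref{main}, and we do not give a value for $\eps(n)$; see the Final Remarks. On the other hand, our proof allows actions with fixed points.

\begin{mainthm}\label{general}
Let $Y$ be a connected Riemannian $n$-manifold, $n\ge2$, such that $\Ric\ge-(n-1)$ on $B_1(p)$ and the closed balls of radius $<1$ around $p$ are compact. Let $\Gamma$ be a properly discontinuous group of isometries of $Y$, generated by elements which displace $p$ by at most $2\eps(n)$. Then $\Gamma$ has a normal nilpotent subgroup of index at most $n^{Cn}$.
\end{mainthm}

Theorem~\ref{main} is the case in which $Y$ is the universal cover of $B_1(p)$. Rescaling gives

\begin{maincor}
A finitely generated discrete group of isometries of a complete $n$-manifold with $\Ric\ge0$, $n\ge2$, has a normal nilpotent subgroup of index at most $n^{Cn}$.
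\end{maincor}

This applies to finite subgroups of $\mathrm O(n)$. For them a bound of this order is known from the sharp form of Jordan's theorem \cite{Col}, which depends on the classification of finite simple groups. We use the classification as well.

A packing argument on the frame bundle, as in Gromov's work on almost flat manifolds \cite{BK}, costs an exponent of order $n^2$. We avoid it by studying only finite abelian subquotients $\gV$ of $\Gamma$. Every point defines a norm on $\gV$, the displacement. A central idea of \cite{KW} is that flows of vector fields with small derivative change these norms very little. Our Partition Theorem is a quantitative form of this idea: outside a set of small measure only $n^{Cn}$ essentially different norms occur. The Orbit Theorem deduces that suitable tuples of elements of $\gV$ have at most $n^{Cn}$ conjugates. Group theory turns this into the index bound, with the help of a separate rank estimate for the alternating composition factors.

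The analysis uses the heat kernel and no limit spaces. Several of its ingredients have predecessors. Monotonicity of the Fisher metric was proved for Ricci flows by Chow and Koirala \cite{CK}. The tensor $W_t$ of section~\ref{sec: fields} is a variant of the one of Gigli and Mantegazza \cite{GM}. Lemma~\ref{commutator} is a pointwise form of the commutator estimate of Ambrosio and Trevisan \cite{AT}. The idea of estimating flows in a quasi-distance built from a kernel is due to Bru\`e and Semola \cite{BS}.

\section*{Organization of the Paper}
\begin{enumerate}
\item[\ref{sec: pre}.] Prerequisites\hfill\pageref{sec: pre}
\item[\ref{sec: entropy}.] The entropy of a covering\hfill\pageref{sec: entropy}
\item[\ref{sec: rank}.] The rank of elementary abelian sections\hfill\pageref{sec: rank}
\item[\ref{sec: fields}.] Vector fields with small derivative\hfill\pageref{sec: fields}
\item[\ref{sec: partition}.] The Partition Theorem\hfill\pageref{sec: partition}
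\item[\ref{sec: orbit}.] The Orbit Theorem\hfill\pageref{sec: orbit}
\item[\ref{sec: margulis}.] Margulis Lemma\hfill\pageref{sec: margulis}
\item[\ref{sec: examples}.] Free actions of symmetric groups\hfill\pageref{sec: examples}
\end{enumerate}
Theorem~\ref{general} is proved in section~\ref{sec: margulis}. Of sections \ref{sec: entropy} to \ref{sec: orbit} that proof uses only Theorems~\ref{rank} and~\ref{orbit}. Section~\ref{sec: examples} proves Theorem~\ref{examples} and can be read on its own.

\section{Prerequisites}\label{sec: pre}

\subsection{Localization}
We first make the curvature bound global by a time change, compare \cite{HS}.

\begin{lem}\label{local}
Let $Y,p,\Gamma$ be as in Theorem~\ref{general}, with generators displacing $p$ by at most $\eps\le1/4$. There is a connected $\Gamma$-invariant open set $X\ni p$ with a complete invariant metric and a smooth invariant measure $m=e^{-\psi}\vol$ such that $|\nabla\psi|\le n$, the generators displace $p$ by at most $C\sqrt n\,\eps$, and the weighted Laplacian satisfies
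\begin{equation}\label{BE}
\tfrac12\Delta|\nabla f|^2-\ml\nabla f,\nabla\Delta f\mr\ge\tfrac1{2n}(\Delta f)^2-|\nabla f|^2 .
\end{equation}
\end{lem}

\begin{proof}
In this proof all operators refer to the original metric $g$. Compose $d(\Gamma p,\cdot)$ with a smooth nonincreasing function which is $1$ on $[0,\frac13]$ and $0$ on $[\frac23,\infty)$. The result is semiconvex and $C$-Lipschitz, and its Laplacian is at least $-Cn$. Its support is cocompact, and Riemannian convolution \cite{GW} commutes with isometries. So we obtain a smooth invariant function $0\le\phi\le1$ with $|\nabla\phi|\le C$ and $\Delta\phi\ge-Cn$, equal to $1$ on $\Gamma B_{1/4}(p)$ and supported in $\Gamma B_{3/4}(p)$.

Let $X$ be the component of $\{\phi>0\}$ containing $p$, with the complete metric $\phi^{-2}g$ and the measure $\phi^{-2}\vol_g$. Then $e^{-\psi}=\phi^{n-2}$, so $\psi$ is $Cn$-Lipschitz in the new metric. The weighted Laplacian is $\phi^2\Delta$, and for it the left side of \eqref{BE} equals
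\begin{multline*}
\phi^4\bigl(|\Hess f|^2+\Ric(\nabla f,\nabla f)\bigr)+\phi^2\bigl(\phi\Delta\phi+|\nabla\phi|^2\bigr)|\nabla f|^2\\
+4\phi^3\Hess f(\nabla f,\nabla\phi)-2\phi^3\ml\nabla f,\nabla\phi\mr\Delta f .
\end{multline*}
This is at least $\frac12\phi^4|\Hess f|^2-Cn\phi^2|\nabla f|^2$. It remains to multiply all distances by $C\sqrt n$.
\end{proof}

\subsection{Notations and conventions}
Up to the end of section~\ref{sec: margulis} we work on $X$. The operators $\Delta$ and $\dv$ refer to $m$.
\begin{enumerate}
\item[$\bullet$] We put $N=\max\{2n,N_0\}$, where $N_0$ is a large absolute integer, and
\[Q=N^4,\qquad t_0=N^{-12}.\]
\item[$\bullet$] $C$ and $c$ are positive absolute constants, independent of $N_0$, whose values may vary. We write $A\lesssim B$ for $A\le CB$, and $A\preceq B$ for $A\le N^CB$.
\item[$\bullet$] A \emph{section} is a group $\gK/\gH$ with $\gH\lhd\gK\subset\Gamma$. The \emph{length} of a coset $a$ at $x$ is $|a|_x=\min_{\gamma\in a}d(x,\gamma x)$. We call $a$ \emph{short} if $|a|_p\le1/Q$.
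\item[$\bullet$] $\mu=w\,m$ is the probability measure with $w$ proportional to $e^{-Qd(p,\cdot)}$. For short $\gamma\in\Gamma$ we have $\mu(\gamma E)\ge\mu(E)/e$.
\item[$\bullet$] $\Ent(\cdot|\cdot)$ is the relative entropy, $d_W$ is the quadratic Wasserstein distance, and $\Fit(\gG)$ is the largest normal nilpotent subgroup of $\gG$.
\item[$\bullet$] A \emph{subset sum} of a list $a_1,\dots,a_j$ in an abelian group is a sum $\sum\epsilon_ia_i$ with $\epsilon_i\in\{0,1\}$. It is \emph{random} if the $\epsilon_i$ are independent and uniform.
\end{enumerate}

\subsection{The heat kernel}
Let $P_t=e^{t\Delta}$ have kernel $p_t(x,y)$, and put $\nu_{x,t}=p_t(x,\cdot)m$ and $\theta_t=1-e^{-2t}$. Times are at most $1/2$, so $t\le\theta_t\le2t$. The following consequences of \eqref{BE} are standard, see \cite{Bak,BGL,Li,Wang}.
\begin{enumerate}
\item[(H1)] For bounded $f$ put $e(\tau)=P_\tau|\nabla P_{t-\tau}f|^2(x)$. Then $e^{2\tau}e(\tau)$ is nondecreasing, and the variance of $P_{t-s}f$ under $\nu_{x,s}$ is $2\int_0^se(\tau)\,d\tau$. In particular $|\nabla P_tf|^2\le e^{2t}P_t|\nabla f|^2$ and $\theta_t|\nabla P_tf|^2\le P_t(f^2)$.
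\item[(H2)] (Li--Yau) $|\nabla_yp_t|^2/p_t\le2\partial_tp_t+CNp_t/t$. It follows that $|\partial_tp_t|\le\partial_tp_t+CNp_t/t$, that $p_s\le(t/s)^{CN}p_t$ for $s\le t$, and that $p_t(x,y)\le e^{CN}/m(B_{\sqrt t}(x))$.
\item[(H3)] (Bismut) $\int(\nabla_v\log p_t(x,\cdot))^4\,d\nu_{x,t}\lesssim|v|^4/t^2$ for $v\in T_xX$.
\item[(H4)] $d_W(\nu,\nu_{x,t})^2\lesssim t\Ent(\nu|\nu_{x,t})$ and $\Ent(P_t\nu|P_t\nu')\lesssim d_W(\nu,\nu')^2/t$ for probability measures $\nu,\nu'$. Both inequalities pass to quotients of $X$ by lifting measures.
\item[(H5)] $\Delta d^2\le2N+2\sqrt Nd$ for $d=d(x,\cdot)$, and $m(B_R(x))\le(R/r)^Ne^{\sqrt NR}m(B_r(x))$ for $r\le R$. So an $r$-separated subset of $B_R(x)$ has at most $(CR/r)^Ne^{C\sqrt NR}$ points.
\item[(H6)] The heat semigroup $\vec P_t$ of the weighted Hodge Laplacian on vector fields satisfies $\nabla P_t=\vec P_t\nabla$. Its kernel is symmetric and has operator norm $\|\vec p_t(x,y)\|\le e^tp_t(x,y)$.
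\end{enumerate}
By the Gaussian bounds and interior estimates, all derivatives of $\log p_t(x,y)$ in $(x,t)$ have finite moments under $\nu_{x,t}$, locally uniformly. This justifies differentiation under the integral sign below. Integrations by parts are justified by Lipschitz cutoff functions and (H2).

By (H5), the function $u=\exp\sqrt{1+d(x,\cdot)^2/(Nt)}$ satisfies $\Delta u\le3u/t$. Hence
\begin{equation}\label{tail}
\int\exp\bigl(d(x,\cdot)/\sqrt{Nt}\bigr)\,d\nu_{x,t}\le C.
\end{equation}
For $t\le t_0$ this gives
\begin{equation}\label{weight}
\int\Bigl|\frac{w}{w(x)}-1\Bigr|\,d\nu_{x,t}\lesssim Q\sqrt{Nt},\qquad\text{so}\qquad\tfrac12w\le P_tw\le2w.
\end{equation}
Integrating the first inequality in (H5) against $w$ gives
\begin{equation}\label{moment}
\int d(p,\cdot)\,d\mu\le2N/Q.
\end{equation}

\subsection{Groups}
We will use the following results.
\begin{enumerate}
\item[(G1)] \cite[Theorem 1.6]{BGT} Let $A\ni1$ be a finite symmetric subset of a group such that $A^2$ is covered by $L$ left translates of $A$. Then there are subgroups $\gH\lhd\gG_0$ such that $\gH\subset A^4$, the group $\gG_0/\gH$ is nilpotent, and $A$ is covered by a number of left cosets of $\gG_0$ which is bounded in terms of $L$.
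\item[(G2)] \cite[Theorem 1.1]{GGMT} If $\ell\in\{3,5\}$ and $\emptyset\ne A\subset\F_\ell^d$ satisfies $|A+A|\le L|A|$, then $A$ is covered by $(2L)^{C}$ cosets of a subgroup of order at most $|A|$.
\item[(G3)] (Gasch\"utz, P\'alfy, Wolf; see \cite{MW}) If $\gG$ is finite and solvable with Frattini subgroup $\Phi(\gG)$, then $\Fit(\gG)/\Phi(\gG)$ is a faithful, completely reducible $\gG/\Fit(\gG)$-module, possibly of mixed characteristic. Moreover $|\gG|\le|\Fit(\gG)|^{13/4}$.
\item[(G4)] \cite[Theorem 5.4.10]{Gor} A finite $\ell$-group without a normal subgroup $\F_\ell^2$ has a cyclic subgroup of index at most $2$.
\item[(G5)] (Classification; see \cite{GLS}) A nonabelian finite simple group $\gT$ has order divisible by $3$ or $5$, and $|\Aut\gT|\le|\gT|^2$. With finitely many exceptions one of the following holds:
\begin{enumerate}
\item[(i)] $\gT$ is alternating;
\item[(ii)] $\gT$ has a solvable subgroup $\gR$ with $[\gR:\Fit(\gR)]\ge|\gT|^c$;
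\item[(iii)] $\gT$ contains $\Mat_b(\F_q)\rtimes(\SL_b(q)\times\SL_b(q))$, where $b\ge40$ and $|\gT|\le q^{Cb^2}$.
\end{enumerate}
Indeed, if $\gT$ is of Lie type and has rank below $200$, a Borel subgroup satisfies (ii). For larger rank $\gT$ contains a central quotient of $\SL_{2b+1}(q)$, with $b$ at least a fifth of the rank, and block matrices give (iii).
\item[(G6)] (Hirsch; see \cite{Seg}) A virtually polycyclic group is nilpotent if all its finite quotients are.
\end{enumerate}

\section{The entropy of a covering}\label{sec: entropy}

For a subgroup $\gU\subset\Gamma$ put $p^\gU_t(x,y)=\sum_{\gamma\in\gU}p_t(x,\gamma y)$. For $v\in T_xX$ define
\[g^\gU_t(v,v)=\int\bigl(\nabla_v\log p^\gU_t(x,\cdot)\bigr)^2d\nu_{x,t},\qquad D_\gU(x,t)=\theta_t\tr g^\gU_t.\]
One should think of $D_\gU(x,t)$ as the dimension of $X/\gU$ near $x$ on the scale $\sqrt t$.

\begin{lem}\label{monotone}
$0\le D_\gU\le n$, and $D_\gU(x,t)$ is nonincreasing in $t$ and in $\gU$.
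\end{lem}

\begin{proof}
By duality, $g^\gU_t(v,v)$ is the supremum of $|\nabla_vP_tf|^2/\Var_{\nu_{x,t}}f$ over all bounded $\gU$-invariant $f$. This gives monotonicity in $\gU$. By (H1), the function $s\mapsto\theta_s^{-1}\Var_{\nu_{x,s}}P_{t-s}f$ is nondecreasing, and it tends to $|\nabla P_tf|^2(x)$ as $s\to0$. Thus $\theta_tg^\gU_t(v,v)\le|v|^2$. Using $P_{t-s}f$ as a test function at time $s$, we also get $\theta_tg^\gU_t\le\theta_sg^\gU_s$.
\end{proof}

If $\gU$ has finite index in $\gK$, put
\[h_{\gK/\gU}(x,t)=\int\log\frac{p^\gK_t(x,\cdot)}{p^\gU_t(x,\cdot)}\,d\nu_{x,t}.\]
If $y$ has law $\nu_{x,t}$, this is the conditional entropy of the orbit $\gU y$ given $\gK y$. It lies between $0$ and $\log[\gK:\gU]$ and is additive in towers. Almost every orbit is free, and conditioning decreases entropy. So for $\gU,\gU'$ between the two groups of a finite abelian section,
\begin{equation}\label{submod}
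h_{\gU/(\gU\cap\gU')}\le h_{\gU\gU'/\gU'}.
\end{equation}

\begin{lem}\label{evolution}
The function $h=h_{\gK/\gU}$ satisfies
\[(\partial_t-\Delta)h=(D_\gU-D_\gK)/\theta_t\qquad\text{and}\qquad|\nabla h|^2\le e^{2t}\partial_th.\]
\end{lem}

\begin{proof}
Put $u_i=p^\gU_t(x,\gamma_iy)$ for coset representatives $\gamma_i$, and $u=\sum u_i$. Then $h$ is the integral of $u\log u-\sum u_i\log u_i$ over $y\in X/\gK$. The identity follows from $(\partial_t-\Delta_x)(u\log u)=-|\nabla_xu|^2/u$ and the same formula for $u_i$.

Now fix $(x,t)$ and let $f=\log(p^\gK_t/p^\gU_t)(x,\cdot)$. The derivatives of this expression in $x$ and $t$ have mean zero. So $\nabla h=\nabla P_tf$ at $x$, and $\partial_th=-\int\ml\nabla f,\nabla_y\log p_t\mr\,d\nu_{x,t}$. The fields $\nabla_y\log p_t^\gU$ and $\nabla_y\log p_t^\gK$ are the orthogonal projections in $L^2(\nu_{x,t})$ of $\nabla_y\log p_t$ onto the $\gU$-invariant and the $\gK$-invariant fields. Hence $\partial_th=P_t|\nabla f|^2(x)$, and (H1) applies.
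\end{proof}

Suppose that $\gU\lhd\gK$. Let $\nu$ be the image of $\nu_{x,t}$ in $X/\gU$, and let $\nu^a$ be its translate by $a\in\gK/\gU$. Put $\beta(a)=\int\sqrt{d\nu\,d\nu^a}$.

\begin{lem}\label{count}
Let $\Sigma\subset\gK/\gU$ be nonempty, and let $h=h_{\gK/\gU}(x,t)$.
\begin{enumerate}
\item[a)] $\log|\Sigma|-\max_{a\in\Sigma}\Ent(\nu|\nu^a)\le h\le2\log\sum_{a\in\gK/\gU}\beta(a)$.
\item[b)] If $|a|_x\le r$ for all $a\in\Sigma$, then $h\ge\log|\Sigma|-Cr^2/t$.
\item[c)] If $t\le t_0$ and $|a|_x\ge N^3\sqrt t$ for all nontrivial $a\in\gK/\gU$, then $h\le e^{-N}$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $h=\int\log(\sum_ad\nu^a/d\nu)\,d\nu$. Both bounds in a) follow from Jensen's inequality, the second after using $\sum s_a\le(\sum\sqrt{s_a})^2$. Part b) follows from a) and (H4).

For c) put $R=N^3\sqrt t$. Cauchy--Schwarz and \eqref{tail} give $\beta(a)\lesssim\exp(-|a|_x/(4\sqrt{Nt}))$. By (H5), at most $(Cj)^Ne^{Cj\sqrt N}$ elements satisfy $jR\le|a|_x<(j+1)R$, and each of them has $\beta(a)\lesssim\exp(-jN^{5/2}/4)$. Now sum over $j\ge1$.
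\end{proof}

\section{The rank of elementary abelian sections}\label{sec: rank}

In this section $\ell$ is $3$ or $5$. The numerical constants are chosen with a view to $\log3>1.098$.

\begin{thm}\label{rank}
If all elements of a section $\gK/\gH\cong\F_\ell^r$ are short, then $r\lesssim N$.
\end{thm}

For the proof we need to know that a little entropy on one scale forces almost full entropy of some subgroup on a comparable scale.

\begin{lem}\label{mixing}
There is an absolute constant $C_*\ge2$ such that the following holds for $C_*t\le1/2$. If $\gU/\gU'\cong\F_\ell^d$, $d\ge1$, and $h_{\gU/\gU'}(x,t)\ge d/100$, then some subgroup $\gW\subset\gU/\gU'$ satisfies $h_\gW(x,C_*t)>1.09\dim\gW$.
\end{lem}

\begin{proof}
Let $\Sigma=\{a\mid\beta(a)\ge e^{-10d}\}$. Lemma~\ref{count} a) gives $|\Sigma|\ge e^{d/200}-5^de^{-10d}\ge e^{d/400}$. The probability measure $\sqrt{d\nu\,d\nu^a}/\beta(a)$ has relative entropies with respect to $\nu$ and $\nu^a$ which add up to $-2\log\beta(a)$. By (H4), the norm $\|a\|=d_W(\nu,\nu^a)$ therefore satisfies $\|a\|^2\lesssim td$ on $\Sigma$.

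Let $\eta>0$ be a small absolute constant, and suppose first that $d\ge1/\eta$. For some $j\le2/\eta$ the $2^j$-fold sumset $A$ of $\Sigma$ satisfies $|A+A|\le e^{\eta d}|A|$. By (G2), $A$ is covered by $e^{C\eta d}$ cosets of a subgroup $\gW$ with $|\gW|\le|A|$. Put $\Sigma'=(A-A)\cap\gW$. Then $|\Sigma'|\ge e^{-C\eta d}|A|$. For small $\eta$ this gives $|\gW|\ge e^{d/800}$ and $|\Sigma'|\ge|\gW|^{0.999}$. If $d<1/\eta$, let $\Sigma'=\gW$ be the group generated by one nonzero element of $\Sigma$.

In both cases $\|a\|^2\lesssim t\dim\gW$ on $\Sigma'$. By (H4) and Lemma~\ref{count} a),
\[h_\gW(x,C_*t)\ge\bigl(0.999\log3-C/C_*\bigr)\dim\gW.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rank}]
We may assume $r\ge1$. For $\gH\subset\gU\subset\gK$ let $c(\gU)=\dim\gK/\gU$, and put
\[\varphi^+_\gU=1.08\,c(\gU)+\frac{c(\gU)^2}{10^4r}-h_{\gK/\gU},\qquad\varphi^-_\gU=0.01\,c(\gU)-h_{\gK/\gU}.\]
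Let $\varphi^\pm=\max_\gU\varphi^\pm_\gU$, so that $0\le\varphi^-\le\varphi^+\le1.1r$. Fix an absolute $t_2>0$ with $e^{2t_2}\le1.01$ and $C_*t_2\le1/2$. We will estimate the Laplacian of
\[F(x)=\int_0^{t_2}(\varphi^+-\varphi^-)(x,t)\,dt\ge0.\]

\step1 \emph{Every maximizer $\gU$ for $\varphi^-(x,t)$ is contained in every maximizer $\gU'$ for $\varphi^+(x,C_*t)$.}

Otherwise $\varphi^-_{\gU\cap\gU'}\le\varphi^-_\gU$ shows that Lemma~\ref{mixing} applies to $\gU/(\gU\cap\gU')$. Let $\gU''$ be the preimage of the subgroup $\gW$ it provides. By \eqref{submod}, replacing $\gU'$ by $\gU'\gU''$ lowers $h_{\gK/\gU'}(x,C_*t)$ by more than $1.09\dim\gW$, while it lowers $c(\gU')$ by $\dim\gW$. This increases $\varphi^+_{\gU'}$, a contradiction.

\step2 \emph{In the sense of distributions, $\Delta F\le Cn-0.06\,r+\varphi^+(\cdot,t_2)$.}

For $\lambda>0$ put $\varphi^\pm_\lambda=\lambda^{-1}\log\sum_\gU\exp(\lambda\varphi^\pm_\gU)$. Let $\pi^\pm$ be the probability measures on the set of all $\gU$ which are proportional to $\exp(\lambda\varphi^\pm_\gU)$. Lemma~\ref{evolution} gives
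\begin{equation}\label{gibbs}
\Delta\varphi^\pm_\lambda=\partial_t\varphi^\pm_\lambda+\theta_t^{-1}\E_{\pi^\pm}(D_\gU-D_\gK)+\lambda\Var_{\pi^\pm}(\nabla h_{\gK/\gU}).
\end{equation}
We subtract the two equations and integrate over $[t_1,t_2]$, $t_1>0$. The variance for $\pi^-$ has a favorable sign.

If neither of $\gU,\gU'$ contains the other, then \eqref{submod} and the quadratic term give
\[\varphi^+_\gU+\varphi^+_{\gU'}\le\varphi^+_{\gU\cap\gU'}+\varphi^+_{\gU\gU'}-2/(10^4r).\]
So $\pi^+(\gU)\pi^+(\gU')$ is exponentially small in $\lambda$. Write variances and covariances as sums over pairs. By Lemma~\ref{evolution} we obtain, locally uniformly as $\lambda\to\infty$,
\begin{align*}
\lambda\Var_{\pi^+}(\nabla h_{\gK/\gU})&\le1.01\,\lambda\sum_{\gU\subsetneq\gU'}\pi^+(\gU)\pi^+(\gU')\bigl(c(\gU)-c(\gU')\bigr)\partial_th_{\gU'/\gU}+o(1)\\
&=-1.01\,\partial_t\E_{\pi^+}c(\gU)+o(1).
\end{align*}
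The integral of this term is at most $1.01r+o(1)$.

Let $d(t)\in[0,n]$ be the largest value of $D_\gU(x,t)$ among the maximizers for $\varphi^+(x,t)$. By Step 1 and Lemma~\ref{monotone}, the middle terms of \eqref{gibbs} contribute in the limit at most
\[\int_{t_1}^{t_2}\frac{d(t)-d(C_*t)}{\theta_t}\,dt\le Cn,\]
because $1/\theta_t=1/(2t)+O(1)$. Finally, by Lemma~\ref{count} c), $(\varphi^+-\varphi^-)(x,t_1)$ tends to $1.0701\,r$ for almost every $x$ as $t_1\to0$. This proves Step 2.

\step3 By Lemma~\ref{count} b), $\varphi^+(x,t)=0$ as soon as $t\ge C(1/Q+d(p,x))^2$. Hence $F(p)\lesssim r/Q^2$, and $\varphi^+(\cdot,t_2)$ vanishes on $B_c(p)$. With $T=N^{-2}$, Step 2 and \eqref{tail} give
\[0\le P_TF(p)\le Cr/Q^2+T\bigl(Cn-0.06\,r+Cr/N\bigr).\]
Thus $r\lesssim n$.
\end{proof}

\section{Vector fields with small derivative}\label{sec: fields}

For $g\ge0$ put $\Mx_Sg=\sup_{0\le s\le S}P_sg$. For a smooth vector field $b$ let
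\begin{gather*}
k_t(x,y)=\ml b(x),\nabla_xp_t(x,y)\mr+\dv_y\bigl(p_t(x,y)b(y)\bigr),\\
\kappa_t(x)=\int|k_t(x,\cdot)|\,dm .
\end{gather*}
Thus $k_t$ is the kernel of the commutator $f\mapsto\ml b,\nabla P_tf\mr-P_t\ml b,\nabla f\mr$.

\begin{lem}\label{commutator}
If $|b|\le1$, then $\frac1S\int_0^S\kappa_t(x)\,dt\preceq1+\Mx_S|\nabla b|(x)$.
\end{lem}

\begin{proof}
By Fatou's lemma and $1$-Lipschitz cutoffs we may assume that $b$ has compact support. Put $g=|\nabla b|+|\dv b|\preceq1+|\nabla b|$. Let $f$ be a test function with $|f|\le1$, and write $u=P_{t-s}f$ and $p_s=p_s(x,\cdot)$. Integration by parts gives
\begin{align*}
\frac d{ds}\int\ml b,\nabla u\mr p_s={}&\int\Bigl(\ml\nabla u,\nabla p_s\mr\dv b-\ml\nabla_{\nabla u}b,\nabla p_s\mr-\ml\nabla_{\nabla p_s}b,\nabla u\mr\Bigr)\\
&+\int p_s\,\Delta u\,\dv b .
\end{align*}
We integrate over $s\in[0,t]$. In the last term we use $|\Delta u|\lesssim N/t$ for $s\le t/2$, which follows from (H2). For $s\ge t/2$ we write $\Delta u=-\partial_su$, integrate by parts in $s$, and use $|\partial_sp_s|\le\partial_sp_s+CNp_s/s$. Both parts are $\lesssim N\Mx_tg(x)$. Since $|\nabla u|\le(t-s)^{-1/2}$, we get
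\[\kappa_t(x)\lesssim N\Mx_tg(x)+\int_0^t(t-s)^{-1/2}\int g\,|\nabla p_s|\,dm\,ds.\]
The average of the last term over $t\in[0,S]$ is at most $2S^{-1/2}\int_0^S\int g|\nabla p_s|\,dm\,ds$. By (H2),
\[|\nabla p_s|\le\sqrt s\,|\nabla p_s|^2/p_s+p_s/\sqrt s\le2\sqrt s\,\partial_sp_s+CNp_s/\sqrt s.\]
One more integration by parts in $s$ bounds the average by $CN\Mx_Sg(x)$.
\end{proof}

For the rest of this section and in the next one we fix a subgroup $\gK\subset\Gamma$. To construct $\gK$-invariant fields, define $a_t(x,y)\colon T_yX\to T_xX$ and an endomorphism $W_t(x)$ of $T_xX$ by
\begin{gather*}
a_t(x,y)=\frac{e^{-t}}{p^\gK_t(x,y)}\sum_{\gamma\in\gK}\vec p_t(x,\gamma y)\,d\gamma_y,\\
W_t(x)=\int a_t(x,y)\,a_t(y,x)\,d\nu_{x,t}(y).
\end{gather*}
By (H6) we have $\|a_t\|\le1$ and $a_t(y,x)=a_t(x,y)^*$. So $0\le W_t\le1$.

\begin{lem}\label{W}
\begin{enumerate}
\item[a)] $W_t$ is nonincreasing in $t$, and for every $x$ we have
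\[\int_0^{t_0}\!\!\int|\nabla_ya_t(y,x)|^2\,d\nu_{x,t}(y)\,dt\le n/2.\]
\item[b)] $g^\gK_{2t}\lesssim W_t/t$.
\item[c)] The function $Z(x)=\int_0^{t_0}\tr(W_t-W_t^2)(x)\,\frac{dt}t$ satisfies $\int Z\,d\mu\lesssim N$.
\end{enumerate}
\end{lem}

\begin{proof}
a) Fix $v\in T_xX$, and put $b=a_t(\cdot,x)v$ and $u=p^\gK_t(x,\cdot)$. The field $e^tub$ solves the Hodge heat equation, and $\Ric+\Hess\psi\ge-1$. So the Bochner formula gives $(\partial_t-\Delta)(u|b|^2)\le-2u|\nabla b|^2$. Integrate over $X/\gK$ and note that $\int_{X/\gK}u|b|^2=\ml W_tv,v\mr$.

b) For bounded $\gK$-invariant $f$ we have $\nabla_vP_{2t}f=e^t\int\ml b,\nabla P_tf\mr\,d\nu_{x,t}$. By (H1), its square is $\lesssim\ml W_tv,v\mr P_{2t}(f^2)(x)/t$.

c) By the semigroup property, $a_{2t}(x,z)$ is the average over $y$ of $a_t(x,y)a_t(y,z)$ with the density $p_t(x,y)p^\gK_t(y,z)/p^\gK_{2t}(x,z)$. Jensen's inequality gives
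\[\tr W_{2t}(x)\le\int\tr\bigl(a_t(y,x)a_t(x,y)W_t(y)\bigr)\,d\nu_{x,t}(y).\]
Integrating in $x$ and using \eqref{weight}, we get $\int\tr W_{2t}\,d\mu\le\int\tr W_t^2\,d\mu+CnQ\sqrt{Nt}$. It remains to note that $\int_0^{t_0}\tr(W_t-W_{2t})\,dt/t\le n\log2$.
\end{proof}

\begin{lem}\label{frame}
There is a function $\cE\ge1$ with $\int\cE\,d\mu\preceq1$ and the following property. Suppose that $0<T_*\le t_0$, and that $W_t(z)$ has at least $i$ eigenvalues $\ge1/2$ for all $t<T_*$. Then there is an orthogonal projection $\Pi\le8W_{T_*/2}(z)$ of rank $i$ such that every vector of length $1/4$ in its image is the value at $z$ of a smooth $\gK$-invariant field $b$ with
\[|b|\le1\qquad\text{and}\qquad\Mx_S\Mx_S|\nabla b|(z)\le\sqrt{\cE(z)/T_*},\qquad S=T_*/N^3.\]
\end{lem}

\begin{proof}
By (H2), $\Mx_Sg\lesssim N\sup_{s\le2S}\frac1s\int_0^sP_\tau g\,d\tau$. Apply the Hardy--Littlewood inequality on the real line to $g$ along the paths of the diffusion starting at $x$. With the Markov property this gives
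\begin{equation}\label{maximal}
\int_\alpha^{\alpha'}P_\tau\bigl((\Mx_Sg)^2\bigr)(x)\,d\tau\lesssim N^2\int_\alpha^{\alpha'+2S}P_\tau(g^2)(x)\,d\tau.
\end{equation}
For $T\le t_0$ put $S'=T/N^2$, $\bar p=\frac1{S'}\int_{T-5S'}^{T-4S'}p_\tau\,d\tau$ and $g_x=|\nabla a_T(\cdot,x)|$. Let
\[\cE_T(z)=\int_{B_{1/Q}(z)}\bigl(\Mx_{S'}\Mx_{S'}g_x(z)\bigr)^2\,\bar p(z,x)\,dm(x).\]
By (H2), $p_\tau\le(1+C/N)p_T$ for $T-5S'\le\tau\le T$. On the domain of integration $w(z)\le e\,w(x)$. So two applications of \eqref{maximal} give $\int\cE_T\,d\mu\preceq\int P_T(g_x^2)(x)\,d\mu(x)$. By Lemma~\ref{W} a), the function $\cE=1+2\int_0^{t_0}\cE_T\,dT$ satisfies $\int\cE\,d\mu\preceq1$.

Given $z$ and $T_*$, choose $T\in(T_*/2,T_*)$ with $\cE_T(z)\le\cE(z)/T_*$. For $u\in T_zX$ with $|u|\le1$ put
\[b(y)=\int_{B_{1/Q}(z)}a_T(y,x)\,a_T(x,z)u\;\bar p(z,x)\,dm(x).\]
This field satisfies the two required bounds, by sublinearity of $\Mx_S$ and Cauchy--Schwarz. Its value at $z$ is $\widetilde Wu$, where $\widetilde W$ is symmetric and $0\le\widetilde W\le2W_T(z)$. Since $\int|\bar p-p_T|\,dm\lesssim1/N$, inequality \eqref{tail} gives $\|\widetilde W-W_T(z)\|\le1/4$. So $\widetilde W$ has $i$ eigenvalues $\ge1/4$, and we let $\Pi$ project onto the span of the corresponding eigenvectors.
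\end{proof}

\section{The Partition Theorem}\label{sec: partition}

\begin{defin}
A bounded, locally Lipschitz, $\gK$-invariant function $F$ is \emph{tame} if, for all $S\le t_0$ and all smooth $\gK$-invariant fields $b$ with $|b|\le1$,
\[|\ml b,\nabla F\mr|\le\Mx_S|\nabla b|+S^{-1/2}\qquad\text{almost everywhere.}\]
\end{defin}

\begin{thm}[Partition Theorem]\label{partition}
Let $0<\delta\le1$, and let finitely many tame functions be given. Then a set of $\mu$-measure at least $9/10$ can be divided into at most $(N/\delta)^{CN}$ measurable pieces, on each of which all these functions oscillate by at most $\delta$.
\end{thm}

The bound depends neither on the number of functions nor on their Lipschitz constants. We will apply it to the following smoothed displacement functions.

\begin{lem}\label{tame}
Let $\gV=\gK/\gH$ be a finite abelian section, and let $0<t_1<t_0$. There are positive functions $\rho_a$, $a\in\gV$, such that
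\begin{enumerate}
\item[a)] $\min\{|a|_x,\sqrt{t_0}\}/\sqrt N\lesssim\rho_a(x)\lesssim\max\{|a|_x,\sqrt{t_1}\}$;
\item[b)] $\rho_{\gamma a\gamma^{-1}}(\gamma x)=\rho_a(x)$ if $\gamma\in\Gamma$ normalizes $\gK$ and $\gH$;
\item[c)] $N^{-C}\log\rho_a$ is tame.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\tau_t(x,y)=\frac12\int|p_t(x,\cdot)-p_t(y,\cdot)|\,dm$ and $d=d(x,y)$. By (H1) and \eqref{tail}, $1-CNt/d^2\le\tau_t\le d/\sqrt t$. Let $\chi$ be $1$ on $[0,\frac13]$, $0$ on $[\frac23,1]$ and linear in between. Put
\[F(x,y)=\int_{t_1}^{t_0}\chi(\tau_t(x,y))\,\frac{dt}t,\qquad\rho_a(x)=\sqrt{t_0}\,\min_{\gamma\in a}e^{-F(x,\gamma x)/2}.\]
We have $\tau_t<\frac13$ for $t\ge Cd^2$, and $\tau_t>\frac23$ for $t\le d^2/(CN)$. This gives a), and shows that locally only finitely many $\gamma$ matter. Part b) is clear. As $\gV$ is abelian, it implies that $\rho_a$ is $\gK$-invariant.

Let $b$ be $\gK$-invariant, $|b|\le1$ and $\gamma\in\gK$. Consider $f=p_t(x,\cdot)-p_t(\gamma x,\cdot)\in L^1(m)$. If $x$ moves with velocity $b(x)$, then $\gamma x$ moves with velocity $b(\gamma x)$, so $f$ has derivative
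\[k_t(x,\cdot)-k_t(\gamma x,\cdot)-\dv(fb).\]
The last term does not change the norm of $f$ to first order, since $\int\dv(|f|b)\,dm=0$. Hence the one-sided derivatives of $\tau_t(x,\gamma x)$ are bounded by $\kappa_t(x)$. By (H1) they are also $\lesssim t^{-1/2}$. Only $C\log N$ dyadic intervals of $t$ contribute to the derivative of $F(x,\gamma x)$. Using Lemma~\ref{commutator} for $t\le S$, and the second bound for $t>S$, we obtain c).
\end{proof}

The main step in the proof of Theorem~\ref{partition} bounds the information about a point which a tame partition of unity can carry.

\begin{prop}\label{information}
Let $f_\xi$ be finitely many positive, locally Lipschitz, $\gK$-invariant functions with sum $1$, and let $\Lambda\ge1$. Suppose that for all $b$ and $S$ as in the definition of tameness,
\[\sum_\xi|\ml b,\nabla f_\xi\mr|\le\Lambda\bigl(\Mx_S|\nabla b|+S^{-1/2}\bigr)\qquad\text{almost everywhere.}\]
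Put $\bar f_\xi=\int f_\xi\,d\mu$. Then $\int\sum_\xi f_\xi\log(f_\xi/\bar f_\xi)\,d\mu\lesssim N\log(N\Lambda)$.
\end{prop}

\begin{proof}
Put
\[e_s=\sum_\xi P_sf_\xi\log\frac{P_sf_\xi}{\bar f_\xi}\ge0,\qquad\cJ_s(v,v)=\sum_\xi\frac{(\nabla_vP_sf_\xi)^2}{P_sf_\xi}.\]
Then $(\partial_s-\Delta)e_s=-\tr\cJ_s$. Duhamel's formula and \eqref{weight} give
\begin{equation}\label{duhamel}
\int e_0\,d\mu\lesssim\int e_{t_0}\,d\mu+\int\!\!\int_0^{t_0}\tr\cJ_s\,ds\,d\mu.
\end{equation}

\step1 \emph{The first term.} By convexity $e_{t_0}(z)\le\Ent(\nu_{z,t_0}|\mu)$. By (H2) and \eqref{tail}, this is at most $CN-\log\bigl(w(z)m(B_{\sqrt{t_0}}(z))\bigr)$. Write $d=d(p,z)$. Two applications of (H5) give
\[\int e^{-Qd(p,\cdot)}dm\le N^{CN}m(B_{1/Q}(p))\le N^{CN}(1+Qd)^Ne^{\sqrt Nd}\,m(B_{\sqrt{t_0}}(z)).\]
So $e_{t_0}(z)\lesssim N\log N+Qd$, and \eqref{moment} yields $\int e_{t_0}\,d\mu\lesssim N\log N$.

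\step2 \emph{Directions which persist to a much larger scale contribute little.} Fix $z$ with $\cE(z)<\infty$. Let $\lambda_1(t)\ge\dots\ge\lambda_n(t)$ be the eigenvalues of $W_t(z)$. Put $T_i=\sup\{t\le t_0\mid\lambda_i(t)\ge1/2\}$, with $\sup\emptyset=0$. For $T_i>0$ let $\Pi_i$ be given by Lemma~\ref{frame} with $T_*=T_i$. We claim that for $R=N^C\Lambda^2\cE(z)$, with $C$ large,
\begin{equation}\label{old}
\sum_i\int_0^{T_i/R}\tr(\cJ_s\Pi_i)\,ds\le1.
\end{equation}
Let $v$ be a unit vector in the image of $\Pi_i$, and let $b$ be the field with $b(z)=v/4$ from Lemma~\ref{frame}. For $s\le S=T_i/N^3$ we have
\[q(s):=\sum_\xi|\nabla_vP_sf_\xi|\le4\kappa_s(z)+4P_s\Bigl(\sum_\xi|\ml b,\nabla f_\xi\mr|\Bigr)(z).\]
By Lemmas~\ref{commutator} and~\ref{frame}, the average of $q$ over $[0,S']$ is $\preceq\Lambda\sqrt{\cE(z)/T_i}$ for every $S'\le S$.

Choose $y$ with law $\nu_{z,s}$, and then $\xi$ with probability $f_\xi(y)$. Then $\zeta=\nabla_v\log P_sf_\xi$ is the conditional expectation of $\nabla_v\log p_s(z,y)$ given $\xi$. By H\"older's inequality and (H3),
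\[\cJ_s(v,v)=\E\zeta^2\le(\E|\zeta|)^{2/3}(\E\zeta^4)^{1/3}\lesssim\bigl(q(s)/s\bigr)^{2/3}.\]
Hence $\int_{S'/2}^{S'}\cJ_s(v,v)\,ds\preceq(\Lambda^2\cE(z)S'/T_i)^{1/3}$. Summing over $S'=2^{-j}T_i/R$, over an orthonormal basis and over $i$ proves \eqref{old}.

\step3 \emph{The remaining directions.} Since the $f_\xi$ are $\gK$-invariant, $\zeta$ is also a conditional expectation of $\nabla_v\log p^\gK_s(z,y)$, for any $v$. So $\cJ_s\le g^\gK_s\lesssim W/s$, where $W=W_{s/2}(z)$.

Let $i=i(s)$ be the number of $j$ with $T_j\ge Rs$, and put $\Pi_0=0$. Then $\Pi_i\le8W$, and therefore
\begin{align*}
\tr\bigl(W(1-\Pi_i)\bigr)&=\tr W-i+\tr\bigl((1-W)\Pi_i\bigr)\\
&\le\sum_{j>i}\lambda_j(s/2)+8\tr(W-W^2).
\end{align*}
The index $j$ occurs on the right only for $s>T_j/R$. For $s>2T_j$ we have $\lambda_j\le2(\lambda_j-\lambda_j^2)$ at time $s/2$. Integrating against $ds/s$ and adding \eqref{old}, we get
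\[\int_0^{t_0}\tr\cJ_s(z)\,ds\lesssim n\log(2R)+Z(z).\]
By Jensen's inequality $\int\log\cE\,d\mu\lesssim\log N$. So Lemma~\ref{W} c) and \eqref{duhamel} finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{partition}]
We use the variational formula of rate distortion theory, compare \cite{CT}. Combine the functions into a map $F\colon X\to\R^j$, where $\R^j$ carries the maximum norm. For a finitely supported probability measure $\omega$ on $\R^j$ put
\[G_{\omega,\Lambda}=\sum_\xi\omega(\xi)e^{-\Lambda|F-\xi|}\le1,\qquad\Psi(\Lambda)=\inf_\omega\int-\log G_{\omega,\Lambda}\,d\mu.\]
The functions $f_\xi=\omega(\xi)e^{-\Lambda|F-\xi|}/G_{\omega,\Lambda}$ satisfy the hypothesis of Proposition~\ref{information} with $2\Lambda$. By Jensen's inequality we have $\Lambda\sum f_\xi|F-\xi|\le-\log G_{\omega,\Lambda}$, and also
\[-\log G_{\bar f,\Lambda/2}\le\sum_\xi f_\xi\log(f_\xi/\bar f_\xi)+\frac\Lambda2\sum_\xi f_\xi|F-\xi|.\]
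Consequently
\[\Psi(\Lambda/2)\le CN\log(N\Lambda)+\tfrac12\Psi(\Lambda)\qquad\text{for all }\Lambda\ge1.\]
Since $F$ is bounded, uniform measures on nets show that $\Psi(\Lambda)/\Lambda\to0$ as $\Lambda\to\infty$. Iteration now gives $\Psi(\Lambda)\lesssim N\log(N\Lambda)$.

Take $\Lambda=(N/\delta)^3$ and an almost optimal $\omega$. By Markov's inequality, $G_{\omega,\Lambda}\ge(N/\delta)^{-CN}$ on a set $E$ with $\mu(E)\ge9/10$. This lower bound is at least $2e^{-\Lambda\delta/4}$. So for $x\in E$ the open ball of radius $\delta/4$ around $F(x)$ has $\omega$-measure at least $\frac12(N/\delta)^{-CN}$. A maximal $\delta/2$-separated subset of $F(E)$ therefore has at most $2(N/\delta)^{CN}$ points, and it yields the pieces.
\end{proof}

\section{The Orbit Theorem}\label{sec: orbit}

A \emph{marking} of a filtration $0=\gV_0\subset\dots\subset\gV_l=\gV$ is a choice of one element in each quotient $\gV_k/\gV_{k-1}$. Automorphisms of $\gV$ act on marked filtrations.

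\begin{thm}[Orbit Theorem]\label{orbit}
Let $\gV=\gK/\gH$ be a finite abelian section generated by short elements. Then $\gV$ has a filtration $(\gV_k)$ of length at most $N^2$, and each $\gV_k$ has a generating list $\Sigma_k$ of length at most $N^2$, such that the following holds. Mark the filtration by arbitrary subset sums $v_k$ of the lists $\Sigma_k$. Then the marked filtration has at most $N^{CN}$ images under the short elements of $\Gamma$ which normalize $\gK$ and $\gH$.
\end{thm}

\begin{proof}
For $k\ge0$ put
\[r_k=N^{-14}Q^{-k},\qquad T_k=Q^4r_k^2\le t_0,\qquad I_k=[Q^{-8}T_k,T_k],\]
and $\sigma_k(t)=\min\{t,T_k-t\}$. Each $t$ lies in at most five of the intervals $I_k$.

\step1 \emph{Choice of a piece.} By \eqref{moment} we can choose $t_1$ so small that on a set of measure $4/5$ we have $d(p,x)\le20N/Q$ and $|a|_x\ge\sqrt{t_1}$ for all $a\ne0$. Let $\rho_a$ be given by Lemma~\ref{tame}. Apply Theorem~\ref{partition} and discard the very small pieces. We find inside our set disjoint pieces $E$ of total measure at least $1/2$, each with $\mu(E)\ge N^{-CN}$, on which all $\log\rho_a$ oscillate by at most $1/Q$.

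For a piece $E$ let $\nu=\mu|_E/\mu(E)$, and put
\begin{gather*}
\Omega(\sigma,t)=\int\bigl(D_\gK(\cdot,t/Q^2)-D_\gK(\cdot,t)\bigr)\,dP_\sigma\nu\ge0,\\
\Omega_k=\int_{I_k}\Omega(\sigma_k(t),t)\,\frac{dt}t.
\end{gather*}
By \eqref{weight}, the sum of the measures $\mu(E)P_\sigma\nu$ over all pieces is at most $2\mu$. Also $\int_0^{t_0}(D_\gK(x,t/Q^2)-D_\gK(x,t))\,dt/t\le2n\log Q$ for every $x$. So we can fix a piece with
\begin{equation}\label{drop}
\sum_k\Omega_k\lesssim N\log N.
\end{equation}
Let $u_\sigma$ be the density of $P_\sigma\nu$, and put $J(\sigma)=\int|\nabla u_\sigma|^2/u_\sigma\,dm$. As $|\nabla\log w|\le Q$, the derivative of $\Ent(P_\sigma\nu|\mu)$ is at most $(Q^2-J)/2$. This entropy lies between $0$ and $\log(2/\mu(E))$. Hence
\begin{equation}\label{fisher}
\int_0^{t_0}J(\sigma)\,d\sigma\lesssim N\log N.
\end{equation}

\step2 \emph{The filtration.} Fix $x\in E$. The group $\ml a\mid\rho_a(x)\le s\mr$ jumps at fewer than $N^2$ values $s\in[r_k,2r_k]$. Indeed, otherwise we find $N^2$ elements with $\rho_a(x)\le2r_k$ whose subset sums are distinct modulo $\ml a\mid\rho_a(x)<r_k\mr$. By Lemma~\ref{tame} a), they give $2^{N^2}$ orbit points which are $cr_k$-separated and lie within $CN^{5/2}r_k$ of $x$. This contradicts (H5).

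So there is $s_k\in[r_k,2r_k]$ such that
\[\gU_k=\ml a\in\gV\mid\rho_a(x)\le s_k\mr\]
is the same group for all $x\in E$. These groups decrease to $0$, and we put $\gU_{-1}=\gV$. Call $k$ \emph{essential} if $\gU_k\ne\gU_{k+1}$. The filtration $(\gV_k)$ consists of the distinct groups $\gU_k$ in increasing order.

At every $x\in E$, the elements outside $\gU_{k+1}$ have length at least $cr_{k+1}$. For $k\ge0$ let $n_k(x)$ be the number of elements of $\gV/\gU_{k+1}$ of length at most $Qr_k$ at $x$. Let $n_{-1}(x)$ be the number of elements of $\gV/\gU_0$ of length at most $1$. By (H5), $n_{-1}\le N^{CN}$ on $E$.

\step3 \emph{The sum of $\int\log n_k\,d\nu$ over all essential $k\ge0$ is $\lesssim N\log N$.}

Fix such a $k$, and let $\gU\subset\gK$ be the preimage of $\gU_{k+1}$. Put
\[H(\sigma,t)=\int h_{\gK/\gU}(\cdot,t)\,dP_\sigma\nu,\qquad A(\sigma,t)=\frac1{\theta_t}\int(D_\gU-D_\gK)(\cdot,t)\,dP_\sigma\nu.\]
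Then $\partial_\sigma H=-\int\ml\nabla h_{\gK/\gU},\nabla u_\sigma\mr\,dm$. By Lemma~\ref{evolution} and Cauchy--Schwarz,
\[\partial_tH-\partial_\sigma H=A,\qquad|\partial_\sigma H|\le\sqrt{2J\,\partial_tH}\le\tfrac12\partial_tH+J(\sigma).\]
It follows that
\begin{equation}\label{twosided}
\partial_tH+\partial_\sigma H\le3A+4J(\sigma),\qquad A\le2\partial_tH+J(\sigma).
\end{equation}
For $t/Q^2\le s\le t/Q$, Lemma~\ref{monotone} gives $\theta_tA(\sigma,t)\le\theta_sA(\sigma,s)+\Omega(\sigma,t)$. We average this with respect to $ds/s$ and use the second inequality in \eqref{twosided}. The result is
\[A(\sigma,t)\le\frac{\Omega(\sigma,t)}t+\frac{4H(\sigma,t)}{t\log Q}+\frac{J(\sigma)}Q.\]
The derivative of $y(t)=H(\sigma_k(t),t)$ is $\partial_tH+\partial_\sigma H$ for $t<T_k/2$, and it is $A$ afterwards. Thus
\[y'(t)\le\frac{12\,y(t)}{t\log Q}+\frac{3\,\Omega(\sigma_k(t),t)}t+\frac{3J(\sigma_k(t))}Q+4J(t).\]
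At the left endpoint $t$ of $I_k$ we have $y(t)\le\int h_{\gK/\gU}(\cdot,2t)\,d\nu\le e^{-N}$, by Lemma~\ref{evolution} and Lemma~\ref{count} c). At the right endpoint, Lemma~\ref{count} b) gives $y(T_k)\ge\int\log n_k\,d\nu-C/Q^2$. Since $\int_{I_k}dt/t=8\log Q$, Gronwall's inequality and \eqref{fisher} yield
\[\int\log n_k\,d\nu\lesssim\Omega_k+\int_{I_k}J(t)\,dt+\frac1N.\]
As $k$ is essential, $n_k\ge2$ on $E$, and the last term can be absorbed on the left. Step 3 now follows from \eqref{drop} and \eqref{fisher}.

\step4 \emph{Counting.} By Step 3 there is $E'\subset E$ with $\mu(E')\ge N^{-CN}$ on which the product of the $n_k$ over all essential $k\ge-1$ is at most $N^{CN}$.

For each essential $k$ choose generators of $\gU_k$ modulo $\gU_{k+1}$, each outside the group generated by $\gU_{k+1}$ and its predecessors. For $k\ge0$ we take them among the elements with $\rho_a\le s_k$ at some point of $E$. For $k=-1$ we take short elements. On $E$ their lengths are at most $C\sqrt Nr_k$ and $CN/Q$, respectively. Their subset sums are distinct modulo $\gU_{k+1}$, so their number $j_k$ satisfies $2^{\min\{j_k,N^2\}}\le n_k$ on $E'$. Hence $\sum j_k\lesssim N\log N$, and $\sum j_k\le N^2$.

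Let the list for $\gU_k$ consist of the elements chosen for all indices $\ge k$. At every $x\in E$, each of its subset sums represents one of the elements counted by $n_k(x)$.

Now let $\gamma_1,\dots,\gamma_j$ be short elements of the normalizer which give distinct images of the marked filtration. If $x\in\gamma_iE'$, then by Lemma~\ref{tame} b) the group $\gamma_i\gU_k\gamma_i^{-1}=\ml a\mid\rho_a(x)\le s_k\mr$ is determined by $x$. Given $x$, there are at most $\prod n_k(\gamma_i^{-1}x)\le N^{CN}$ possibilities for the image of the marking. So no point lies in more than $N^{CN}$ of the sets $\gamma_iE'$. Each of them has measure at least $\mu(E')/e$, and hence $j\le N^{CN}$.
\end{proof}

\section{Margulis Lemma}\label{sec: margulis}

We begin with two algebraic lemmas. Both say that random subset sums have large orbits.

\begin{lem}\label{pgroups}
Let a nontrivial $\ell$-group $\gS$ act faithfully on a finite abelian group $\gW$ of squarefree exponent prime to $\ell$. Then a random subset sum $v$ of any generating list of $\gW$ satisfies $\E\log|\gS v|\ge\frac16\log(\ell|\gS|)$.
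\end{lem}

\begin{proof}
We use induction on $|\gW|$. Suppose that $\gW=\gW_1\oplus\gW_2$ is a nontrivial invariant splitting. Let $\gS_1$ be the group induced on $\gW_1$, and let $\gS_2$ be the kernel, which is faithful on $\gW_2$. Then $|\gS v|\ge|\gS_1v_1|\,|\gS_2v_2|$, and the claim follows. If both $\gS_i$ are nontrivial, we even get the bound $\frac16\log(\ell^2|\gS|)$.

So let $\gW$ be irreducible. Then a nontrivial normal subgroup of $\gS$ fixes no nonzero vector. Suppose that $\gS$ has a normal subgroup $\gU\cong\F_\ell^2$. Its centralizer $\gS'$ has index at most $\ell$. Since $\gU$ is abelian and not cyclic, some $1\ne g\in\gU$ has a fixed space $\gW_1\ne0$. The splitting $\gW=\gW_1\oplus(g-1)\gW$ is $\gS'$-invariant. Both groups $\gS'_i$ are nontrivial, because $\gU$ acts nontrivially on $\gW_1$ and $g\in\gS_2'$. Thus $\E\log|\gS v|\ge\frac16\log(\ell^2|\gS'|)$, which suffices.

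Otherwise (G4) provides a nontrivial cyclic subgroup $\gU$ of index at most $2$. All its subgroups are normal in $\gS$, so it acts freely on $\gW\setminus\{0\}$. As $v\ne0$ with probability at least $1/2$, we get $\E\log|\gS v|\ge\frac12\log|\gU|\ge\frac16\log(\ell|\gS|)$.
\end{proof}

\begin{lem}\label{matrices}
Let $\gB_j=\SL_{b_j}(q_j)\times\SL_{b_j}(q_j)$ act on $\gW_j=\Mat_{b_j}(\F_{q_j})$, where $b_j\ge40$. Let $(\gV_k)$ be a filtration of $\bigoplus\gW_j$ by subgroups, marked by random subset sums $v_k$ of generating lists of the $\gV_k$. Then its stabilizer $\gS$ in $\gB=\prod\gB_j$ satisfies
\[\E\log[\gB:\gS]\ge\tfrac1{400}\sum_jb_j^2\log q_j.\]
\end{lem}

\begin{proof}
We need three facts about $\Mat_b(\F_q)$.
\begin{enumerate}
\item[(i)] The orbit of a matrix of rank $r$ has at least $q^{r(2b-r)-3}$ elements. This follows by counting the matrices of given rank and determinant.
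\item[(ii)] A subgroup of order $q^{\vartheta b^2}$ contains a matrix of rank at least $\vartheta b$, compare \cite{Del}. Indeed, the maps $x\mapsto\sum_{0\le i<b-r}c_ix^{q^i}$ of $\F_{q^b}$ form a group of order $q^{b(b-r)}$ whose nonzero elements have rank greater than $r$. A subgroup meeting it trivially has order at most $q^{br}$.
\item[(iii)] If a subgroup contains a matrix of rank $r$, a random subset sum of its generators $y_i$ has expected rank at least $r/2$. Indeed, some $r\times r$ minor of $\sum t_iy_i$ is a nonzero polynomial of degree $r$. Where the rank is $r'$, it vanishes to order at least $r-r'$. By the Schwartz--Zippel lemma with multiplicities \cite{DKSS}, the average order of vanishing of a nonzero polynomial on the cube $t_i\in\{0,1\}$ is at most half its degree.
\end{enumerate}

For a subgroup $\gU$ of a direct product, let $\gU^{(j)}$ consist of the $j$-th components of those elements whose first $j-1$ components are trivial. Then $[\gB:\gS]=\prod[\gB_j:\gS^{(j)}]$. Fix $j$, and write $b=b_j$, $q=q_j$. Let $k$ be the first index for which $|\gV_k^{(j)}|=q^{\vartheta b^2}$ with $\vartheta>1/100$.

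The group $\gV_k^{(j)}$ is invariant under $\gS^{(j)}$. If $\vartheta\le1/2$, then (i) and (ii) give
\[\log_q[\gB_j:\gS^{(j)}]\ge\vartheta(2-\vartheta)b^2-3-\vartheta b^2\ge b^2/400.\]
If $\vartheta>1/2$, then by (ii) and (iii) the $j$-th component of $v_k$ has expected rank at least $b/4$. Its orbit under $\gS^{(j)}$ lies in a coset of $\gV_{k-1}^{(j)}$. So by (i),
\[\E\log_q[\gB_j:\gS^{(j)}]\ge b^2/4-3-b^2/100\ge b^2/400.\qedhere\]
\end{proof}

\begin{prop}\label{finite}
Let $\gG$ be a finite section. Suppose that $\Fit(\gG)$ is generated by short elements, and that all elements of $\gG/\Fit(\gG)$ are short. Then $[\gG:\Fit(\gG)]\le N^{CN}$.
\end{prop}

\begin{proof}
Suppose first that $\gG$ is solvable. Put $\gV=\Fit(\gG)/\Phi(\gG)$ and $\gB=\Fit(\gG/\Fit(\gG))$. By (G3) it suffices to bound $|\gB|$. Take the filtration of Theorem~\ref{orbit}, and let $\gB'\subset\gB$ be its stabilizer. Independent random subset sums $v_k$ define a random subset sum $v$ of a generating list of $\gW=\bigoplus\gV_k/\gV_{k-1}$. Theorem~\ref{orbit} says that
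\[[\gB:\gB']\,|\gB'v|\le N^{CN}.\]
By complete reducibility, the Sylow $\ell$-subgroup of $\gB$ acts trivially on the $\ell$-part of $\gV$. So it acts faithfully on the part prime to $\ell$. By coprimality, the Sylow $\ell$-subgroup $\gB'_\ell$ of $\gB'$ acts faithfully on the corresponding part of $\gW$. Since $\gB'$ is nilpotent, $|\gB'v|=\prod_\ell|\gB'_\ell v|$. Lemma~\ref{pgroups} gives $\E\log|\gB'v|\ge\frac16\log|\gB'|$, and so $|\gB|\le N^{CN}$.

In general let $\gR$ be the solvable radical of $\gG$. Then $\Fit(\gR)=\Fit(\gG)$, so $[\gR:\Fit(\gG)]\le N^{CN}$ by the solvable case. The socle $\gT_1\times\dots\times\gT_k$ of $\gG/\gR$ is a product of nonabelian simple groups and has trivial centralizer. Thus $|\gG/\gR|\le k!\prod|\gT_i|^2$. All elements of the socle are short.

By (G5) and Theorem~\ref{rank} we have $k\lesssim N$. This takes care of $k!$ and of the exceptions in (G5). The degrees of the alternating factors add up to $\lesssim N$, by Theorem~\ref{rank} applied to disjoint $3$-cycles. For the factors of type (ii) we apply the solvable case to the product of their solvable subgroups. For the factors of type (iii) we combine Theorem~\ref{orbit} with Lemma~\ref{matrices}. In each of the three cases the product of the orders is at most $N^{CN}$.
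\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
We pass to $X$ by Lemma~\ref{local}. In this proof \emph{bounded} means bounded in terms of $n$. For small $\eps(n)$, words of bounded length in the given generators are short. We use two elementary facts. If an orbit has more than $j$ points, then the words of length at most $j$ already reach more than $j$ of them. A subgroup of index $j$ is generated by words of length at most $2j$.

\step1 \emph{$\Gamma$ has a nilpotent subgroup of bounded index.}

By (H5), the set $A=\{\gamma\in\Gamma\mid|\gamma|_p\le1/(4Q)\}$ satisfies the hypothesis of (G1) with $L=C^N$. Let $\gH\lhd\gG_0$ be the resulting groups. For small $\eps(n)$ the index of $\gG_0$ in $\Gamma$ is bounded, by the first fact. All elements of $\gH$ are short, so $[\gH:\Fit(\gH)]$ is bounded by Proposition~\ref{finite}.

Apply Theorem~\ref{orbit} to the abelianization $\gV$ of $\Fit(\gH)$. For small $\eps(n)$ the two facts show that each of its marked filtrations has at most $N^{CN}$ images under all of $\gG_0$. Let the markings run through the single entries of the lists. We obtain a subgroup $\gG_1\subset\gG_0$ of bounded index which acts trivially on all $\gV_k/\gV_{k-1}$ and on $\gH/\Fit(\gH)$.

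The lower central factors of $\Fit(\gH)$ are quotients of tensor powers of $\gV$, so $\gG_1$ acts unipotently on them. Hence $\gG_1\cap\gH$ lies in a term of the upper central series of $\gG_1$. As $\gG_0/\gH$ is nilpotent, so is $\gG_1$.

\step2 By Step 1 the index of $\Fit(\Gamma)$ is bounded. We decrease $\eps(n)$ once more, so that $\Fit(\Gamma)$ is generated by short elements and all its cosets are short.

Only finitely many normal subgroups contain $\Fit(\Gamma)$ properly, and none of them is nilpotent. By (G6) there is a normal subgroup $\Gamma_0\subset\Fit(\Gamma)$ of finite index in $\Gamma$ modulo which they are still not nilpotent. Then $\Fit(\Gamma/\Gamma_0)=\Fit(\Gamma)/\Gamma_0$. Proposition~\ref{finite} gives $[\Gamma:\Fit(\Gamma)]\le N^{CN}$, which is at most $n^{Cn}$ after enlarging $C$.
\end{proof}

\section{Free actions of symmetric groups}\label{sec: examples}

We remove fixed points by a fiberwise version of the surgery of Sha and Yang \cite{SY}. Each step costs two dimensions.

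\begin{lem}\label{surgery}
Let a finite group act isometrically on a closed connected manifold $(M,g)$ with $\Ric>0$. Let $Z$ be an invariant closed submanifold of codimension $a+1\ge6$, and put $r=d(Z,\cdot)$. For small $\eps$ let $M'$ be obtained from $\{r\ge\eps\}\times\Sph^2$ by collapsing the spheres over $\{r=\eps\}$. Then $M'$ has a metric with $\Ric>0$ which is invariant under the action on the first factor.
\end{lem}

\begin{proof}
Near $Z$ write $g=dr^2+g_r$. The shape operator of the level sets is $A=\Pi/r+O(1)$, where $\Pi$ is the projection of rank $a$ onto the tangent space of the normal sphere. By the Gauss equation $\Ric_{g_r}=(a-1)\Pi/r^2+O(1/r)$. Fix a small $r_1$, and a cutoff function $\chi$ which is $1$ for $r\le r_1$ and $0$ for $r\ge2r_1$. Put
\begin{gather*}
\alpha=a/2,\qquad u=\chi(r)(\eps/r)^\alpha,\qquad V=1-u,\\
\hat g=V^{-1}dr^2+g_r+(2\eps/\alpha)^2\,V\,g_{\Sph^2}.
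\end{gather*}
This metric is a product for $r\ge2r_1$. It is smooth at $r=\eps$, since $V(\eps)=0$ and $V'(\eps)=\alpha/\eps$.

Let $e=\sqrt V\partial_r$. The formulas for hypersurfaces and warped products give
\begin{align*}
\Ric_{\hat g}(e,e)&=V\Ric_g(\partial_r,\partial_r)-\tfrac12V'\tr A-V'',\\
\Ric_{\hat g}(e,v)&=\sqrt V\Ric_g(\partial_r,v),\\
\Ric_{\hat g}(v,v)&=V\Ric_g(v,v)+u\Ric_{g_r}(v,v)-\tfrac32V'\ml Av,v\mr
\end{align*}
for $v$ tangent to a level set in $M$. The tangent space of $\Sph^2$ is an eigenspace with eigenvalue
\[\frac{\alpha^2-\eps^2V'^2}{4\eps^2V}-\tfrac12V''-\tfrac12V'\tr A.\]
Suppose that $r\le r_1$. Then $V'=\alpha u/r$ and $V''=-\alpha(\alpha+1)u/r^2$. The fraction above is at least $\alpha^2(1+u)/(4\eps^2)\ge\alpha^2u/(2r^2)$. So on $\Sph^2$ the Ricci curvature is at least $(u/r^2)(\alpha/2+O(r))$. Identifying $e$ with $\partial_r$, we have on the other directions
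\[\Ric_{\hat g}=\Ric_g+\frac u{r^2}\Bigl(\alpha\,e\otimes e+\bigl(\tfrac a4-1\bigr)\Pi+O(r)\Bigr).\]
The error terms are uniform in $\eps$, and $a/4-1>0$.

The term of order $u/r^2$ is not yet positive on the directions in $\ker\Pi$ tangent to the level sets. We therefore pass to $e^{2\delta u}\hat g$. With respect to $\hat g$ we have
\begin{align*}
\Delta u&=Vu''+\tfrac32V'u'+Vu'\tr A\\
&=-\frac u{r^2}\Bigl(\alpha(\alpha-1)V+\tfrac32\alpha^2u+O(r)\Bigr)\le-\frac u{r^2}
\end{align*}
for small $r_1$. Moreover $|\nabla u|^2$ and $\Hess u$ are $O(u/r^2)$, and $\Hess u$ is $O(u/r)$ if one argument is one of the directions just mentioned. The conformal change adds
\[-\delta(\Delta u)\hat g-\delta(\dim M'-2)\Hess u+O(\delta^2|\nabla u|^2)\]
to the Ricci tensor. So if first $\delta$ and then $r_1$ is chosen small, the Ricci curvature is positive on $\{r\le r_1\}$ for all $\eps<r_1$. On $\{r\ge r_1\}$ we have $u\to0$ in $C^2$ as $\eps\to0$, while the radius of $\Sph^2$ tends to $0$. So for small $\eps$ the Ricci curvature is positive there as well.
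\end{proof}

\begin{proof}[Proof of Theorem~\ref{examples}]
For an isometric action of a finite group, let $c(x)$ be the codimension at $x$ of the fixed set of the stabilizer of $x$. By the slice theorem, the set $Z$ on which $c$ is maximal is an invariant closed submanifold of codimension $\max c$. If $\max c\ge6$, we can apply Lemma~\ref{surgery}. The manifold $M'$ is connected. A point of $M'$ over $x\in M$ has the same stabilizer as $x$. It also has the same value of $c$, since $\nabla r$ is tangent to the fixed sets. So the maximal value of $c$ has been removed.

We start with $\Sym(k)$ acting on the unit sphere of $(\R^6)^k$ by permuting the factors. Here $c$ takes the values $0,6,\dots,6(k-1)$. After at most $k-1$ steps we have a free isometric action on a closed connected manifold with $\Ric>0$ of dimension at most $8k-3$. The fundamental group of the quotient maps onto $\Sym(k)$. A product with a round sphere of dimension at least $2$ gives every dimension $n\ge8k-1$.
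\end{proof}

\section*{Final Remarks}

The only ineffective ingredient of the proof is the number of cosets in (G1). It enters $\eps(n)$ but not the index. Any explicit bound for it gives an explicit $\eps(n)$.

By \cite{KW}, the nilpotent group of Theorem~\ref{main} has rank at most $n$. So its quotient by the torsion subgroup has a nilpotent basis of length at most $n$. The same holds for a further subgroup whose index is bounded by the inexplicit constant of \cite{KW}. Our argument studies one abelian section at a time, and it gives no control of the nilpotency class. This leaves the following question open.

\begin{problem}
Can the subgroup of index at most $n^{Cn}$ in Theorem~\ref{main} be chosen with a nilpotent basis of length at most $n$?
\end{problem}

\end{document}
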